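# Irrational α- and δ-invariants of Fano varieties, and Tian's stabilization conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct ℚ-Fano varieties of Picard number one whose α-invariant and δ-invariant are both irrational. In particular, no anticanonical ℚ-divisor computes α. This answers Tian's question negatively in the case α > 1 left open by Birkar. We also disprove Tian's stabilization conjecture in its original form, for smooth Fano varieties with the anticanonical polarization.

## 1. Introduction

We work over ℂ. A *ℚ-Fano variety* is a projective klt variety $X$ with $-K_X$ ample. Put

$$\alpha(X)=\inf_{0\le D\sim_{\mathbb Q}-K_X}\operatorname{lct}(X,D),\qquad \alpha_k(X)=\min_{D\in|-kK_X|}k\operatorname{lct}(X,D).$$

Each $\alpha_k(X)$ is rational, or $+\infty$ if the linear system is empty, and $\alpha(X)=\inf_k\alpha_k(X)$. Tian's stabilization problem ([T1, Question 1], [T2, Conjecture 5.3]) has two standard forms.

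**(S)** If $X$ is a smooth Fano variety, then $\alpha_k(X)=\alpha(X)$ for all large $k$.

**(R)** If $X$ is a ℚ-Fano variety, then $\alpha_k(X)=\alpha(X)$ for some $k$. In particular $\alpha(X)$ is rational. (See for instance [MG, Conjecture 1.4].)

A related question is whether the stability threshold $\delta(X)$ of [FO, BJ] is always rational.

### Previous results

Cheltsov [Ch] settled the case of smooth del Pezzo surfaces, and Jin and Rubinstein [JR] proved (S) for toric manifolds. Birkar [Bi] proved (R) when $\alpha(X)\le1$. Liu, Xu and Zhuang [LXZ] proved that $\delta(X)$ is rational when $\delta(X)<\frac{n+1}{n}$, where $n=\dim X$.

The known counterexamples to stabilization use polarizations other than $-K_X$. Ahmadinezhad, Cheltsov and Schicho [ACS] showed that $\alpha<\alpha_1$ for the hyperplane class on a general surface of degree at least 8 in $\mathbb P^3$. Jin [Ji] found a polarized surface with $\alpha_k=\alpha$ exactly for even $k$, and noted that the anticanonical Fano case remained open. Abban and Zhuang [AZ] found irrational *local* δ-invariants at points of cubic surfaces, but those points do not compute the global invariant.

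### New results

For $n=140$ or $n\ge3077$, put

$$d=2n+2,\quad a=d-1,\quad m=6\Big\lfloor\frac{d+3}{19}\Big\rfloor-1,\quad \theta=\frac{3a-2}{ad},\quad A=11-10\theta m. \tag{1}$$

Then $A$ is a positive rational number.

**Theorem A.** *There is a form $f(x_0,x_1,x_2)$ of degree $d$ such that*

$$X=\{f+z_1^d+\dots+z_{n-4}^d+z_{n-3}^a+z_{n-2}^a+z_{n-1}^2=0\}\subset\mathbb P(\underbrace{a,\dots,a}_{n-1},d,d,ad/2)$$

*is a ℚ-factorial ℚ-Fano variety of dimension $n$ and Picard number one, with*

$$\alpha(X)=\frac{aA}{2\sqrt{10}}\notin\mathbb Q .$$

*Hence $\alpha_k(X)>\alpha(X)$ for every $k$, and (R) is false. If $n\ge 3077$, then also*

$$\delta(X)=\frac{(n+1)\,aA}{4\sqrt{10}+20(n-2)m/d}\notin\mathbb Q .$$

For $n=140$ this gives $\alpha(X)=30793/(141\sqrt{10})$. For log Fano pairs, irrational α-invariants already occur on $\mathbb P^2$ (Proposition 3.3).

**Theorem B.** *Let $Y$ be the blow-up of $\mathbb P^8$ along the Segre variety $\mathbb P^2\times\mathbb P^2$. For every $n\ge 8$, the smooth Fano variety $Y\times(\mathbb P^1)^{n-8}$ has*

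$$\alpha=\frac29,\qquad \alpha_k=\frac{k}{\lfloor 9k/2\rfloor}\quad(k\ge1).$$

*Hence (S) is false, and $\alpha_k$ need not even be eventually monotone.*

The varieties in Theorem A are singular. We do not decide (R) for smooth Fano varieties, where by Birkar's theorem a counterexample would need $|-K_X|=\emptyset$. We have not tried to minimize dimensions.

### Method

The key idea of [ACS, Lemma 5.1] is that counting sections of large multiples of $H$ gives $\alpha(S,H)\le 2/\sqrt{H^2}$, and that this bound can beat every hyperplane section. Such a volume bound is usually irrational. We arrange for a weighted version of it to be an *equality*, so that it beats the divisors of every degree.

This takes three steps.

1. We need a valuation for which the count of sections is sharp. It comes from OpenAI's proof of Nagata's conjecture [OA, Te] (§2).
2. That valuation does not compute $\alpha(\mathbb P^2)$. We add a boundary that makes it the minimizer (§3).
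3. We remove the boundary by a Thom–Sebastiani construction that preserves α (§4).

We compute δ in §5. Section 6 proves Theorem B and is independent of §§2–5. For the related recent examples of irrational Seshadri constants, see [LU, Ro].

### Standard facts

**(F1)** If $Y$ is smooth, $D\ge0$ and $\operatorname{mult}_qD\le1$, then $(Y,D)$ is lc at $q$. It is klt at $q$ if the inequality is strict.

**(F2)** *Inversion of adjunction* [KM, Theorem 5.50]. Let $F$ be a normal Cartier prime divisor on a normal Gorenstein variety $Y$, and let $D\ge0$ be ℚ-Cartier with $F\not\subset\operatorname{Supp}D$. Then $(F,D|_F)$ is klt if and only if $(Y,F+D)$ is plt near $F$. For a smooth curve $F$ on a smooth surface, $(Y,F+D)$ is lc at $q\in F$ if $(F\cdot D)_q\le1$, also for real coefficients.

**(F3)** Let $U$ be a normal hypersurface and let $\omega$ generate its canonical sheaf. Then $(U,\gamma\operatorname{div}h)$ is klt if and only if $|h|^{-2\gamma}|\omega|^2$ is locally integrable.

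**(F4)** [DK, Theorem 0.2]. Log canonical thresholds on a manifold are lower semicontinuous. If $\gamma$ is less than the threshold of a holomorphic function $h$ along a compact set $K$, then $h'\mapsto\int_K|h'|^{-2\gamma}$ is continuous at $h$.

**(F5)** [Re]. Let $L$ be a nef divisor on a smooth projective surface with $L^2\ge5$. If $|K+L|$ has a base point, then some effective divisor $C$ has $(L\cdot C,C^2)=(0,-1)$ or $(1,0)$.

## 2. Very general monomial valuations

Let $\mathcal P_k\subset\mathbb C[x_1,x_2]$ be the space of polynomials of degree at most $k$, and let $p\in\mathbb A^2\subset\mathbb P^2$ be the origin. For $\xi\in\mathbb C^9$ put $x=x_1$ and $y=x_2-\sum_{i=1}^9\xi_ix_1^i$. Define

$$v_s\Big(\sum c_{ij}x^iy^j\Big)=\min\{i+sj: c_{ij}\ne0\}.$$

**Proposition 2.1.** *For very general $\xi$, every $k$ and every nonzero $h\in\mathcal P_k$,*

$$v_s(h)\le\frac{18+s}{28}\sqrt{10}\,k\qquad(1\le s\le10).$$

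The essential input is $v_s(h)\le\sqrt s\,k$ for $s>9$. It is proved by the method of [OA] in [Te, Theorem C]; see also [It]. Bounds for smaller $s$ are in [DHKRS]. We claim no novelty in this section. For completeness we give a proof along the lines of [OA], by degenerating to spaces of monomials.

*Proof.* Let $\mathcal V$ be a finite-dimensional space of holomorphic functions on a complex surface. Say that a finite set $\Lambda\subset\mathbb Z_{\ge0}^2$ *detects* $\mathcal V$ if, at some point and in some local coordinates, the map $\mathcal V\to\mathbb C^\Lambda$ given by Taylor coefficients is injective. Injectivity is an open condition. So if bases of spaces $\mathcal V_\tau$ converge locally uniformly to a basis of $\mathcal V_0$, then any $\Lambda$ detecting $\mathcal V_0$ detects $\mathcal V_\tau$ for small $\tau$.

For a convex polygon $Q\subset\mathbb R^2$, let $\mathcal L(Q)$ be the span of the functions $t_1^it_2^j$ on $(\mathbb C^*)^2$ with $(i,j)\in Q\cap\mathbb Z^2$. Call $Q$ *admissible* if, for all $k\ge1$, every $\Lambda$ detecting $\mathcal L(kQ)$ also detects $\mathcal P_k$. Admissibility is invariant under $GL_2(\mathbb Z)$. Let $T_w$ be the triangle with vertices $(0,0),(w,0),(0,1/w)$. Clearly $T_1$ is admissible.

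*Step 1: compression.* Slide each vertical slice of $Q$ until its lower end lies on the horizontal axis, and call the result $Q^\downarrow$. We claim that $Q^\downarrow$ is admissible if $Q$ is.

Suppose the $i$-th column of $kQ\cap\mathbb Z^2$ has $n_i$ points and starts at height $j_i$. Then $\mathcal L(kQ)$ has the basis $t_1^it_2^{j_i}(t_2-1)^l$, $0\le l<n_i$. Substitute $t_2=1+\tau t_2'$, divide by $\tau^l$, and let $\tau\to0$. The limits $t_1^i(t_2')^l$ are distinct monomials in $\mathcal L(kQ^\downarrow)$. This proves the claim.

*Step 2: triangles.* Suppose that $Q$ is an admissible triangle of area $1/2$, and that a primitive integral linear form maps $Q$ onto an interval of length $w$. Then $T_w$ is admissible.

Indeed, we may take the form to be the first coordinate. Then $Q^\downarrow$ is a triangle of height $1/w$ whose base lies on the horizontal axis and has length $w$. Compressing it horizontally gives $T_w$.

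Using the form $i+lj$, we see that if $T_w$ is admissible, so is $T_{l/w}$ for every integer $l\ge w^2$. From $w=1$ we obtain $2$ and $3$. From $2$ we obtain successively $5/2$, $14/5$ and $20/7$.

*Step 3: a nodal cubic.* Let $b\in(0,1/3)$ be irrational and put $b'=3-b$. Choose an irreducible nodal cubic $\{G=0\}$ and local coordinates at its node in which $G=t_1t_2$. Give $t_1,t_2$ the rationally independent weights $b,b'$.

Write a nonzero $h\in\mathcal P_k$ as $G^eh'$ with $G\nmid h'$, and let $\rho$ be the weighted order of $h'$. Intersecting with the two branches of the cubic, Bézout's theorem gives $\rho/b+\rho/b'\le3(k-3e)$. That is, $\rho\le bb'(k-3e)$. So the exponent of the lowest-weight term of $h$ lies in $kQ$, where

$$Q=\operatorname{conv}\{(0,0),(b',0),(\tfrac13,\tfrac13),(0,b)\}.$$

Take a basis of $\mathcal P_k$ with distinct lowest terms and rescale the coordinates by $(\tau^b,\tau^{b'})$. After normalization the basis converges to its lowest monomials. Hence $Q$ is admissible.

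Now apply $(i,j)\mapsto(i-j,j)$ and compress. Since $bb'<1$, the result is the triangle with vertices $(-b,0),(b',0),(0,\frac13)$. It has area $1/2$, and the form $i+9j$ maps it onto $[-b,3]$. So $T_{3+b}$ is admissible.

*Step 4: valuations.* Let $T_w$ be admissible with $1\le w^2\le10$. The set $\Lambda=kT_w\cap\mathbb Z^2$ detects $\mathcal L(kT_w)$, using the coordinates $t_1-1,t_2-1$. Hence it detects $\mathcal P_k$. Thus in some local coordinates on $\mathbb A^2$, the monomial valuation of weights $(1,w^2)$ is at most $wk$ on $\mathcal P_k\setminus\{0\}$.

Since $1\le w^2\le10$, this valuation depends only on its centre and on the 9-jet of the curve where the second coordinate vanishes. After an affine transformation it is therefore $v_{w^2}$ for some $\xi$. Consequently the Zariski open condition

$$v_{w^2}(h)\le wk\quad\text{for all }0\ne h\in\mathcal P_k \tag{2}$$

on $\xi$ is nonempty. For very general $\xi$, (2) holds for all $k$, for $w\in\{1,2,\frac52,\frac{14}5,\frac{20}7,3\}$, and for a countable dense set of $w\in[3,\sqrt{10}]$. By continuity of $v_s(h)$ in $s$, it holds on that whole interval.

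For $9\le s\le10$ the proposition follows, because $\sqrt s/(18+s)$ is increasing there. Now let $w<w'$ be consecutive members of the finite list, and let $w^2\le s\le w'^2$. Since $v_s\le(s/w^2)v_{w^2}$ and $v_s\le v_{w'^2}$ on polynomials, we have $v_s(h)\le k\min(s/w,w')$. The ratio $28\min(s/w,w')/(18+s)$ is largest at $s=ww'$. Its five maximal values are

$$\frac{14}5,\quad\frac{70}{23},\quad\frac{392}{125},\quad\frac{40}{13},\quad\frac{98}{31},$$

and each is less than $\sqrt{10}$. ∎

Fix such a $\xi$ from now on.

## 3. A log del Pezzo surface with irrational α-invariant

Put $\nu=1-\theta m$ and $\lambda=A/\sqrt{10}$, so that $A=1+10\nu$. We claim that

$$0<\nu\le\tfrac1{18},\qquad\theta<\tfrac12,\qquad\lambda<\tfrac12. \tag{3}$$

Indeed, $\theta<3/d$ and $(6d-109)/19\le m<6d/19$, so $\theta m<18/19$. For $n\ge3077$ we have $d\ge6156$, and

$$\theta m\ge\frac{18}{19}\Big(1-\frac2{3a}\Big)\Big(1-\frac{109}{6d}\Big)\ge\frac{18}{19}\Big(1-\frac{19}d\Big)\ge\frac{17}{18}.$$

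For $n=140$ we have $d=282$, $m=89$ and $\nu=4393/79242<1/18$. Finally $\lambda\le14/(9\sqrt{10})<1/2$.

A basis of a filtered vector space is *compatible* with the filtration if every step is spanned by a subset of the basis. The next lemma is the weighted form of the count in [ACS].

**Lemma 3.1.** *The maximum of $v_{10}$ on $\mathcal P_k\setminus\{0\}$ is $\sqrt{10}\,k+o(k)$. The average of $v_{10}$ over a basis of $\mathcal P_k$ compatible with $v_{10}$ is $\frac23\sqrt{10}\,k+O(1)$.*

*Proof.* Order the monomials $x^iy^j$ by $i+10j$ and then by $j$. The lowest exponents of the nonzero elements of $\mathcal P_k$ form a set of $\dim\mathcal P_k=k^2/2+O(k)$ lattice points. By Proposition 2.1 they lie in $kT_{\sqrt{10}}$, which has $k^2/2+O(k)$ lattice points. So they fill this triangle up to $O(k)$ points. On the triangle, $i+10j$ has maximum $\sqrt{10}\,k$ and mean $\frac23\sqrt{10}\,k$. ∎

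**Lemma 3.2.** *There is a reduced plane curve $B=\{f=0\}$ of degree $d$, smooth away from $p$, whose germ at $p$ consists of $m$ branches $y=c_ix^{10}+O(x^{11})$ with distinct $c_i$.*

*Proof.* Let $Z\to\mathbb P^2$ be the blow-up of the first ten infinitely near points of $\{y=0\}$ at $p$. The exceptional curves form a chain $E_1,\dots,E_{10}$ with $\operatorname{ord}_{E_i}=v_i$. We have $E_i^2=-2$ for $i<10$ and $E_{10}^2=-1$.

Let $H$ be the pull-back of a line and put $\mathcal E=\sum iE_i$. Then

$$K_Z=-3H+\mathcal E,\qquad \mathcal E\cdot E_i=0\ \ (i<10),\qquad\mathcal E\cdot E_{10}=-1,\qquad\mathcal E^2=-10.$$

The divisor $M=19H-6\mathcal E$ has $M^2=1$ and $M\cdot E_{10}=6$. If $\widetilde C$ is the strict transform of a plane curve $C$, then Proposition 2.1 gives

$$M\cdot\widetilde C=19\deg C-6v_{10}(C)>0.$$

So $M$ is nef, and the only irreducible curves of $M$-degree zero are $E_1,\dots,E_9$.

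Write $d+3=19r+r'$ with $0\le r'<19$, so that $r\ge15$. Put $L=rM+r'H$. Then $L$ is nef, $L^2\ge5$, and $K_Z+L=dH-m\mathcal E$. An effective divisor $C$ with $L\cdot C\le1$ is supported on $E_1,\dots,E_9$, so $L\cdot C=0$ and $C^2$ is even. By (F5), $|dH-m\mathcal E|$ is free.

A general member is smooth, misses $E_1,\dots,E_9$, and meets $E_{10}$ transversally in $m$ points. Its image in $\mathbb P^2$ is the required curve. ∎

In particular $v_s(f)=ms$ for $1\le s\le10$. After rescaling $f$, its initial form for $v_{10}$ is $f_0=\prod_i(y-c_ix^{10})$.

**Proposition 3.3.** *For every effective ℚ-divisor $D$ of degree 1 on $\mathbb P^2$ and every $0\le\lambda'<\lambda$, the pair $(\mathbb P^2,\theta B+\lambda'D)$ is klt. The log Fano pair $(\mathbb P^2,\theta B)$ has α-invariant $a\lambda/2\notin\mathbb Q$.*

*Proof.* We first show that $(\mathbb P^2,\theta B+\lambda D)$ is lc. Away from $p$ the multiplicity of the boundary is at most $\theta+\lambda<1$, so (F1) applies.

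Over $p$, start from $Z$ and keep blowing up nodes of the exceptional chain until the strict transform $\widetilde D$ passes through no node. This terminates, by the Euclidean algorithm applied to each branch of $D$. All these blow-ups are toric in $(x,y)$. So each exceptional curve $F$ has $\operatorname{ord}_F=q_Fv_s$, with $q_F$ a positive integer and $1\le s\le10$. Its log discrepancy for our pair is

$$q_F\big(1+\nu s-\lambda v_s(D)\big).$$

This is nonnegative, because Proposition 2.1 and (3) give

$$1+\nu s-\lambda v_s(D)\ \ge\ 1+\nu s-\frac{(1+10\nu)(18+s)}{28}=\frac{(10-s)(1-18\nu)}{28}\ \ge\ 0.$$

Thus every exceptional curve has coefficient at most 1 in the log pull-back. Since $\widetilde B$ and $\widetilde D$ avoid the nodes of the chain, the log pull-back is lc at the nodes.

Any other point $q$ of the chain lies on a single curve $F$. The maximal ideal of $p$ pulls back to $\mathcal O(-\sum q_{F'}F')$, so

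$$\widetilde D\cdot F\le\widetilde D\cdot\sum q_{F'}F'=\operatorname{mult}_pD\le1.$$

Also $(\widetilde B\cdot F)_q\le1$. Hence $((\theta\widetilde B+\lambda\widetilde D)\cdot F)_q\le\theta+\lambda<1$, and (F2) shows that the log pull-back is lc at $q$.

We have shown that, for every divisor $F$ over $\mathbb P^2$, the log discrepancy of $(\mathbb P^2,\theta B)$ along $F$ is at least $\lambda\operatorname{ord}_FD$ for all $D$. Choosing $D$ through the centre of $F$ shows that it is positive. This gives the klt assertion.

Finally, $v_{10}$ has log discrepancy $A$ for $(\mathbb P^2,\theta B)$, and $\sup_Dv_{10}(D)=\sqrt{10}$ by Lemma 3.1. So $\lambda$ cannot be increased. Since $-(K_{\mathbb P^2}+\theta B)$ has degree $3-\theta d=2/a$, the α-invariant is $a\lambda/2$. ∎

## 4. Removing the boundary

### The variety

Take $f$ from Lemma 3.2, with $p=[1:0:0]$, and put

$$g(z)=z_1^d+\dots+z_{n-4}^d+z_{n-3}^a+z_{n-2}^a+z_{n-1}^2.$$

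Give $x_0,x_1,x_2$ degree $a$, and give $z_1,\dots,z_{n-1}$ the degrees $(e_1,\dots,e_{n-1})=(a,\dots,a,d,d,ad/2)$. Then $f+g$ has degree $ad$, and

$$\sum e_i-ad=2-3a=-\theta ad. \tag{4}$$

Let $R=\mathbb C[x_0,x_1,x_2,z]/(f+g)$, $V=\operatorname{Spec}R$ and $X=\operatorname{Proj}R$.

The singular locus of $V$ is the line $\ell=\{x_1=x_2=0,\ z=0\}$. So $R$ is normal, and it is factorial by Grothendieck's theorem on complete intersections that are regular in codimension 3 [Gr, XI.3.14].

Since $\gcd(a,d)=1$, the group $\mathbb C^*$ acts freely on $V$ outside a subset of codimension at least 2. Thus $X$ is locally the quotient of a slice by a finite group acting freely in codimension 1. This has the following consequences.

- The group $\operatorname{Cl}X$ is generated by $\mathcal O_X(1)$. So $X$ is ℚ-factorial of Picard number one.
- We have $H^0(X,\mathcal O_X(k))=R_k$, and $-K_X=\mathcal O_X(2)$ by (4).
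- The klt property and log canonical thresholds may be computed on $V\setminus\{0\}$.

Put $U=V\cap\{x_0=1\}\subset\mathbb A^{n+1}$. Its only singular point is the origin $o$. The action map $\mathbb C^*\times U\to V\cap\{x_0\ne0\}$ is an étale cover, so thresholds along $\ell\setminus\{0\}$ are thresholds at $o\in U$.

For a multi-index $J$ put $|J|=\sum e_iJ_i$. Restriction to $U$ gives the normal form

$$R_k=\bigoplus_J\mathcal P_{k_J}\,z^J,\qquad k_J=\frac{k-|J|}a. \tag{5}$$

Here $J$ runs over the multi-indices with $J_{n-1}\le1$ and $k_J\in\mathbb Z_{\ge0}$.

### Two estimates

**Lemma 4.1.** *Let $G\in\mathbb C[t_1,\dots,t_N]$ be a nonsquare, and let $h=h_0(t)+zh_1(t)\ne0$. At any smooth point $q$ of $\{z^2=G\}$, the restriction of $h$ satisfies*

$$\operatorname{ord}_qh\le\deg(h_0^2-Gh_1^2).$$

*Proof.* Put $\bar h=h_0-zh_1$. On the hypersurface, $h\bar h$ equals the nonzero polynomial $h_0^2-Gh_1^2$. If $z(q)\ne0$, the $t_i$ are local coordinates and the claim is clear.

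If $z(q)=0$, then $dG\neq0$ at the image of $q$. So the double cover has the local form $(z,t')\mapsto(z^2,t')$, and pull-back at most doubles orders of vanishing. Also $\operatorname{ord}_qh=\operatorname{ord}_q\bar h$, because the covering involution fixes $q$. Hence $2\operatorname{ord}_qh\le2\deg(h_0^2-Gh_1^2)$. ∎

All our variables have degree at least $a$. Therefore

$$\operatorname{ord}_qh\le 2k/a\qquad(0\ne h\in R_k,\ q\in V\setminus\ell). \tag{6}$$

Let $W=\{g=-1\}\subset\mathbb A^{n-1}$, and let $dz/dg$ denote the residue form on the smooth level sets of $g$.

**Lemma 4.2.** *Fix $k\ge1$ and $0<\gamma<a/(2k)$. There is a constant $C$ such that every nonzero $P=\sum c_Jz^J$, with $c_J\in\mathbb C$ and $J$ as in (5), satisfies*

$$\int_W|P|^{-2\gamma}\,|dz/dg|^2\le C\,\big(\max_J|c_J|\big)^{-2\gamma}.$$

*Proof.* Let $\widehat W=\{t^d+g(z)=0\}$, where $t$ has degree $a$, and let $\widehat\omega$ be its residue form. This cone is smooth away from $0$. Put $\widehat P=\sum c_Jt^{k_J}z^J$. By Lemma 4.1, $\widehat P$ has order at most $2k/a$ at every point of $\widehat W\setminus\{0\}$. By (F1), its threshold there exceeds $\gamma$.

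Put $\rho(t,z)=\max(|t|^{1/a},\max_i|z_i|^{1/e_i})$, and let $K$ be the compact set $\{1\le\rho\le2\}\subset\widehat W$. By (F4), compactness of $\{\max|c_J|=1\}$, and homogeneity in $(c_J)$,

$$\int_K|\widehat P|^{-2\gamma}|\widehat\omega|^2\le C'\big(\max|c_J|\big)^{-2\gamma}. \tag{7}$$

Consider the finite étale cover

$$\mathbb C^*\times W\to\widehat W\cap\{t\ne0\},\qquad(\tau,\eta)\mapsto\big(\tau^a,(\tau^{e_i}\eta_i)_i\big).$$

It pulls $\widehat P$ back to $\tau^kP(\eta)$. By (4), it pulls $\widehat\omega$ back to a constant multiple of $\tau^{2-2a}\frac{d\tau}\tau\wedge\frac{d\eta}{dg}$. Integrate first over the annulus $1\le|\tau|\rho(1,\eta)\le2$. The left side of (7) becomes a positive constant times

$$\int_W\rho(1,\eta)^{2(2a-2+\gamma k)}\,|P(\eta)|^{-2\gamma}\,|d\eta/dg|^2 .$$

The lemma follows, since $\rho(1,\eta)\ge1$ and its exponent is positive. ∎

### The lower bound for α

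**Proposition 4.3.** *Let $k\ge1$, $0\ne h\in R_k$ and $0<\gamma<a\lambda/k$. Then $(X,\gamma\operatorname{div}h)$ is klt.*

*Proof.* By (3) we have $\gamma<a/(2k)$. So the pair is klt on $V\setminus\ell$, by (6) and (F1). It remains to prove that $|h|^{-2\gamma}|\omega|^2$ is integrable near $o\in U$, where $\omega$ is the residue form of $U$. Off the null set $\{f=0\}$ we have $\omega=\pm dx_1\wedge dx_2\wedge(dz/dg)$.

Write $h=\sum h_Jz^J$ as in (5), and fix an index $I$ with $h_I\ne0$. Given $(x_1,x_2)$ with $f\ne0$, choose $\tau$ with $\tau^{ad}=f(1,x_1,x_2)$. The substitution $z_i=\tau^{e_i}\eta_i$ identifies the fibre of $U$ over $(x_1,x_2)$ with $W$. By (4) and Lemma 4.2, the integral over this whole fibre is

$$|f|^{-2\theta}\int_W\Big|\sum_Jh_J\tau^{|J|}\eta^J\Big|^{-2\gamma}|d\eta/dg|^2\ \le\ C\,|f|^{-2\theta}\Big(|h_I|\,|f|^{|I|/(ad)}\Big)^{-2\gamma}. \tag{8}$$

Regard $h_I$ as a ternary form of degree $k_I$, and put

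$$D=\frac ak\Big(\operatorname{div}h_I+\frac{|I|}{ad}B\Big).$$

This is an effective ℚ-divisor of degree 1 on $\mathbb P^2$. Since $\gamma k/a<\lambda$, the pair $(\mathbb P^2,\theta B+(\gamma k/a)D)$ is klt by Proposition 3.3. Hence the right side of (8) is locally integrable in $(x_1,x_2)$. Fubini's theorem and (F3) finish the proof. ∎

In particular $X$ is klt, so it is a ℚ-Fano variety. Every effective ℚ-divisor that is ℚ-linearly equivalent to $-K_X$ has the form $\frac2k\operatorname{div}h$ with $h\in R_k$. Therefore $\alpha(X)\ge a\lambda/2$.

### The upper bound for α

Put $\mu=10m/d$. On $\mathbb A^{n+1}$ use the coordinates $(x,y,z)$ and the weights

$$\operatorname{wt}x=1,\qquad\operatorname{wt}y=10,\qquad\operatorname{wt}z_i=\mu e_i/a.$$

For a polynomial $\Phi$, let $\operatorname{wt}\Phi$ be the lowest weight of its monomials, and let $\operatorname{in}\Phi$ be the sum of its terms of that weight.

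The equation of $U$ has weight $10m$ and initial form $f_0+g$. By (4), the sum of the weights of all the coordinates is $11+10m(1-\theta)=10m+A$.

If $(U,\gamma\operatorname{div}\Phi)$ is klt at $o$, then $(\mathbb A^{n+1},U+\gamma\operatorname{div}\Phi)$ is lc at $o$ by (F2). Testing this on the monomial valuation $\operatorname{wt}$ gives

$$\operatorname{lct}_o(U,\Phi)\le A/\operatorname{wt}\Phi. \tag{9}$$

By Lemma 3.1 there are $h\in\mathcal P_j\subset R_{aj}$ with $\operatorname{wt}h=\sqrt{10}\,j+o(j)$. Apply (9) to them and let $j\to\infty$. We obtain $\alpha(X)\le aA/(2\sqrt{10})=a\lambda/2$.

This proves the formula for $\alpha(X)$ in Theorem A.

## 5. The δ-invariant

Assume $n\ge3077$. Let $k=aj$ tend to infinity through sufficiently divisible integers, and put $N=\dim R_k$. By the definition of δ in [FO] and the existence of the limit [BJ],

$$\delta(X)=\frac a2\lim_k\Delta_k,\qquad\Delta_k=jN\inf\operatorname{lct}\big(X,\operatorname{div}(h_1\cdots h_N)\big).$$

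The infimum is over all bases $h_1,\dots,h_N$ of $R_k$.

We use two facts of linear algebra, as in [AZ]. Any two filtrations of a finite-dimensional space have a common compatible basis. A basis compatible with a valuation maximizes, among all bases, the sum of the values of that valuation.

Filter $R_k$ by $\operatorname{wt}$, using the normal form (5). Applying the two facts to $\operatorname{wt}$ and an arbitrary divisorial valuation, we see that the infimum may be restricted to bases compatible with $\operatorname{wt}$. Fix such a basis and put $\Phi=h_1\cdots h_N$.

**The weight of $\Phi$.** Put

$$\kappa_k=\frac1{jN}\sum_Jk_J\dim\mathcal P_{k_J}.$$

This is the average fraction of the degree carried by $x_0,x_1,x_2$ in the monomial basis of $R_k$ given by (5). In that basis the exponent of $z_{n-1}$ is at most 1. The fractions carried by the other $n+1$ variables equidistribute in the standard $n$-simplex. Hence $\kappa_k\to3/(n+1)$.

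Since $\operatorname{wt}z^J=\mu(j-k_J)$, Lemma 3.1 gives

$$\sigma_k:=\frac{\operatorname{wt}\Phi}{jN}=\frac{2\sqrt{10}}3\kappa_k+\mu(1-\kappa_k)+O(1/j)\ \longrightarrow\ \sigma:=\frac{2\sqrt{10}+(n-2)\mu}{n+1}.$$

The number $\sigma_k$ does not depend on the compatible basis. By (9), $\Delta_k\le A/\sigma_k$.

**Multiplicities on the weighted tangent cone.** Let $U_0=\{f_0+g=0\}$. Since the $c_i$ are distinct, $U_0$ is smooth away from $o$. It is also normal and irreducible.

The forms $\operatorname{in}h_i$ are a basis of

$$\mathcal G=\bigoplus_J\operatorname{in}(\mathcal P_{k_J})\,z^J,$$

where $\operatorname{in}(\mathcal P_l)$ is the span of the initial forms of elements of $\mathcal P_l$. The space $\mathcal G$ injects into $\mathbb C[U_0]$, because its elements have degree at most 1 in $z_{n-1}$. So $\operatorname{in}\Phi=\prod\operatorname{in}h_i$ is nonzero on $U_0$.

Let $\mathcal G_l\subset\mathcal G$ be the sum of the summands with $k_J\le l$. By Proposition 2.1, elements of $\operatorname{in}(\mathcal P_{k_J})$ have ordinary degree at most $\sqrt{10}\,k_J$ in $(x,y)$. The monomial $z^J$ has ordinary degree at most $j-k_J$. Thus elements of $\mathcal G_l$ have ordinary degree at most $j+3l$.

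Let $q\in U_0\setminus\{o\}$. By Lemma 4.1, nonzero elements of $\mathcal G_l$ vanish at $q$ to order at most $2j+6l+C$, where $C$ is the ordinary degree of $f_0+g$. Compare the basis $\operatorname{in}h_i$ with a basis of $\mathcal G$ compatible with both $\operatorname{ord}_q$ and $(\mathcal G_l)$. This gives

$$\operatorname{ord}_q(\operatorname{in}\Phi)\le\sum_J(2j+6k_J+C)\dim\mathcal P_{k_J}=jN\beta_k,\qquad\beta_k:=2+6\kappa_k+C/j.$$

**The lower bound.** Let $\gamma>0$ be rational with $jN\gamma<\min(A/\sigma_k,1/\beta_k)$. By (F1), the pair $(U_0,\gamma\operatorname{div}\operatorname{in}\Phi)$ is klt away from $o$.

Let $\omega_0$ be the residue form of $U_0$. Under weighted scaling, the measure $|\operatorname{in}\Phi|^{-2\gamma}|\omega_0|^2$ is homogeneous of degree $2(A-\gamma\operatorname{wt}\Phi)>0$. Summing over shells shows that it is integrable near $o$. By (F3), the pair is klt at $o$ as well.

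Weighted scaling also gives a family of hypersurfaces with divisors over $\mathbb A^1$. Its special fibre is $(U_0,\operatorname{in}\Phi)$, and over $\mathbb C^*$ it is the product family with fibre $(U,\Phi)$. By (F2) applied to the total space, $(U,\gamma\operatorname{div}\Phi)$ is klt at $o$. On $V\setminus\ell$ the pair is klt by (6), because $\beta_k\ge2$. We conclude that

$$\min(A/\sigma_k,\,1/\beta_k)\le\Delta_k\le A/\sigma_k .$$

It remains to compare the two limits. By (3), $A\le14/9$ and $\mu\ge\frac{10}3\theta m\ge85/27$. Also $\mu<60/19<\sqrt{10}$, so $\sigma\ge n\mu/(n+1)$. Since $n>840$,

$$\frac A\sigma\le\frac{42}{85}\cdot\frac{n+1}n<\frac{n+1}{2n+20}=\lim_k\frac1{\beta_k}.$$

Hence $\Delta_k\to A/\sigma$ and $\delta(X)=aA/(2\sigma)$. This number is irrational, because $A$ and $\mu$ are positive rationals. The proof of Theorem A is complete. ∎

## 6. Proof of Theorem B

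As in Jin's example [Ji], we reduce to invariant divisors and find a parity obstruction.

View $\mathbb P^8$ as the space of $3\times3$ matrices $(u_{ij})$, and the Segre variety $\Sigma$ as the locus of rank one. Let $H$ be the pull-back of a hyperplane to $Y$, and let $E$ be the exceptional divisor. The $2\times2$ minors generate the ideal of $\Sigma$. So $|H|$ and $|2H-E|$ embed $Y$ in $\mathbb P^8\times\mathbb P^8$, and

$$-K_Y=9H-3E=3H+3(2H-E)$$

is ample.

Let $p_1,p_2,p_3$ be the leading principal minors. A minor of size $i$ has multiplicity $i-1$ along $\Sigma$. So the strict transform $D_i$ of $\{p_i=0\}$ has class $iH-(i-1)E$.

**Lemma 6.1.** *The pair $(Y,D_1+D_2+D_3+E)$ is lc.*

*Proof.* We use the antidiagonal degeneration familiar from Frobenius splitting [Kn]. Put

$$\Psi=p_1p_2p_3\cdot(u_{22}u_{33}-u_{23}u_{32})\cdot u_{33},$$

and give $u_{ij}$ the weight $ij$. The lowest-weight term of each factor is its antidiagonal term. So $\Psi$ degenerates to

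$$\pm u_{11}\cdot u_{12}u_{21}\cdot u_{13}u_{22}u_{31}\cdot u_{23}u_{32}\cdot u_{33}.$$

This monomial is squarefree, so $\operatorname{lct}_0\Psi=1$ by (F4). Since $\Psi$ is homogeneous, $(\mathbb P^8,\operatorname{div}\Psi)$ is lc.

The multiplicity of $\Psi$ along $\Sigma$ is 4, and $\Sigma$ has codimension 4. Hence $E$ has coefficient 1 in the log pull-back to $Y$. That pull-back is therefore at least $D_1+D_2+D_3+E$. ∎

Let $\Gamma$ be the connected solvable group acting on $Y$ by invertible lower triangular matrices on the left and invertible upper triangular matrices on the right. By the LU decomposition, the complement of $D_1\cup D_2\cup D_3\cup E$ is a single $\Gamma$-orbit.

By Borel's fixed point theorem, the closure of the $\Gamma$-orbit of any member of $|-kK_Y|$ contains a $\Gamma$-invariant member. By semicontinuity, the threshold of that member is no larger. So $\alpha_k(Y)$ is computed by the divisors

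$$D=c_1D_1+c_2D_2+c_3D_3+c_4E\sim-kK_Y,\qquad c_i\in\mathbb Z_{\ge0}.$$

Lemma 6.1 gives $\operatorname{lct}(Y,D)=1/\max_ic_i$. The linear equivalence amounts to

$$c_1+2c_2+3c_3=9k,\qquad2c_1+c_2+3c_4=9k.$$

Thus every $c_i$ is at most $\lfloor9k/2\rfloor$. This bound is attained by

$$(c_1,c_2,c_3,c_4)=\begin{cases}\big(\frac{9k}2,\,0,\,\frac{3k}2,\,0\big)&k\text{ even},\\[3pt]\big(\frac{9k-1}2,\,1,\,\frac{3k-1}2,\,0\big)&k\text{ odd}.\end{cases}$$

So $\alpha_k(Y)=k/\lfloor9k/2\rfloor$ and $\alpha(Y)=2/9$.

For $Y\times(\mathbb P^1)^{n-8}$, let the affine group also act on each factor $\mathbb P^1$. Each factor contributes one more invariant prime divisor, whose coefficient must be $2k\le\lfloor9k/2\rfloor$. The sum of all the invariant prime divisors is still lc. Hence the same formulas hold. ∎
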